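\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rate}{\mathcal{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\dx}{\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

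\begin{document}
\title{LDP for the largest eigenvalue in random unitary representations of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Draw an $\mathrm{SU}(N)$ representation of a closed orientable surface group of genus at least two from the Atiyah--Bott--Goldman measure. We show that the largest eigenvalue of any self-adjoint polynomial in this representation satisfies a large deviation principle with speed $N$, and we identify the rate function. A large deviation principle follows for the spectral gap of a random flat bundle over a closed hyperbolic surface.
\end{abstract}

\section{Introduction}
The probability that a large random matrix has an eigenvalue away from its limiting spectrum was first computed, on the exponential scale, from the explicit eigenvalue density of the Gaussian ensembles~\cite{BDG}. Guionnet and Husson~\cite{GH} showed that tilting by spherical integrals can replace this density, and the method was refined in~\cite{DGH} by recording a profile of the top eigenvector. For Gaussian Kronecker matrices, Guionnet, Husson and Reker~\cite{GHR1} took the profile to be a Gram matrix. In their proof, the tilted vector splits into a bulk part and a multiple of the top eigenvector. The annealed integral at the resulting profile, whose entropy is a log-determinant, then gives the cost of the outlier. The same authors have since treated polynomials in GOE and GUE matrices~\cite{GHR2}. Polynomials in independent Haar unitaries were treated by Austin~\cite{Aus} through his annealed entropy of positive definite functions.

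\medskip
These results rest on independence. A tuple of independent Haar unitaries is a random representation of a free group, and one may ask what happens once the matrices must satisfy a relation. The basic example is the fundamental group of a closed surface. Its $\mathrm{SU}(N)$ representations carry the symplectic volume of Atiyah, Bott and Goldman~\cite{AB,Gol}, which is also the small-area limit of the two-dimensional Yang--Mills measure.

\medskip
Magee~\cite{Mag1,Mag2} proved that, under this measure, the expected trace of every nontrivial element stays bounded as $N\to\infty$. Dahlqvist~\cite{Dah} proved that the normalized traces converge in probability. Magee also raised the questions of concentration and of operator norms, and expected the latter to be very hard~\cite[Sect.~1.2]{Mag2}. For random permutation representations of surface groups, norms converge by~\cite{MPvH}. Random unitary bundles have a nearly optimal spectral gap over non-compact finite-area hyperbolic surfaces, whose fundamental groups are free~\cite{Zar,Hide}.

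\medskip
In this article we prove a full large deviation principle (LDP) for the extreme eigenvalues under the Atiyah--Bott--Goldman measure. We know of no earlier result that determines their exponential rates. We follow the strategy of~\cite{GHR1}, with the Gram matrix extended to a positive definite function on the group, as in~\cite{Aus}. The new difficulty is the annealed integral. We compute it by cutting the surface along a separating curve. The entropy turns out to be the sum of the entropies of the two pieces minus that of the curve.

\subsection{Definition of the Model}
Fix $g\geq2$, put $G=\mathrm{SU}(N)$, and let
\[
\Gamma=\langle a_1,b_1,\dots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\rangle,\qquad c=[a_1,b_1]=[b_g,a_g]\cdots[b_2,a_2].
\]
The subgroups $A=\langle a_1,b_1\rangle$, $B=\langle a_2,\dots,b_g\rangle$ and $Z=\langle c\rangle$ are free, and $\Gamma=A*_ZB$. For $\Lambda\in\{A,B\}$ we label the generators $x_1,\dots,x_n$ so that $c=[x_1,x_2]\cdots[x_{n-1},x_n]$. For $\Lambda=Z$ we take $n=1$ and $x_1=c$. A tuple $X\in G^n$ is identified with a representation of $\Lambda$, and $u(X)$ is the image of the word $u$.

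For $\Lambda\in\{A,B\}$, the coarea formula disintegrates the Haar probability measure of $G^n$ as $\int\nu^\Lambda_C\,\dx C$. Here $\dx C$ is the Haar probability measure of $G$, and $\nu_C^\Lambda$ is the quotient of the two volume forms on the regular part of the fibre $\{c(X)=C\}$. By Frobenius' formula, its mass is $p_\Lambda(C)=\sum_\chi\chi(C)/d_\chi^{\,n-1}$ for a.e.\ $C$, where $\chi$ runs over the irreducible characters and $d_\chi$ is the degree. We have $\|\chi\|_{L^q}\leq d_\chi^{1-2/q}$, and $\sum_\chi d_\chi^{-s}\to1$ as $N\to\infty$ for every $s>0$ by~\cite[Thm.~2]{GLM}. Hence
\begin{equation}\label{eq-Lq}
\lim_{N\to\infty}\|p_\Lambda-1\|_{L^q(G)}=0\qquad(2\leq q<\infty).
\end{equation}
Our model is the random representation $U_N:\Gamma\to G$ whose restrictions to $A$ and $B$ have the joint law
\begin{equation}\label{eq-model}
\P=\frac{\int\nu_C^A\otimes\nu_C^B\,\dx C}{\int p_Ap_B\,\dx C}.
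\end{equation}

This is the Atiyah--Bott--Goldman measure. Indeed, weight the Haar measure of $G^{2g}$ by the heat kernel $Q_t$ evaluated at the relator. Sengupta~\cite[Thm.~1]{Sen} proved that, on continuous conjugation-invariant functions, this measure converges as $t\to0$ to a multiple of the symplectic volume. On a product $F_1\otimes F_2$ it converges to $\int\nu_C^A(F_1)\nu_C^B(F_2)\,\dx C$, because $Q_t$ is an approximate identity on $L^2(G)$.

The denominator in~\eqref{eq-model} tends to one. By~\eqref{eq-Lq} and the Cauchy--Schwarz inequality, for large $N$ and every Borel set $E\subset G^n$,
\begin{equation}\label{eq-transfer}
\P(U_N|_\Lambda\in E)\leq2\,\mathrm{Haar}(E)^{1/2},\qquad\Lambda\in\{A,B,Z\}.
\end{equation}

Fix a self-adjoint element $f=\sum_\gamma f_\gamma\otimes\gamma$ of $M_L(\C[\Gamma])$. We study the largest eigenvalue $\lambda_1(U_N(f))$ of the $LN\times LN$ matrix $U_N(f)=\sum_\gamma f_\gamma\otimes U_N(\gamma)$. We write $r_\infty=r_\infty(f)$ for the top of the spectrum of $f$ in the regular representation.

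\subsection{Statement of the Main Result}
Let $U$ be a unitary representation of a group $\Lambda$, and let $v=(v_1,\dots,v_k)$ be a tuple of vectors. The \emph{profile} of $v$ is the function
\[
\rho(U,v):\ \gamma\mapsto\big(\langle v_i,U(\gamma)v_j\rangle\big)_{i,j=1}^k .
\]
Let $\cP_k(\Lambda)$ be the set of all profiles, that is, of all $M_k$-valued positive definite functions, with the topology of pointwise convergence. A profile $\Phi$ determines the representation $U_\Phi$ generated by its vectors. We write $\lambda_1(f;\Phi)$ for the top of the spectrum of $U_\Phi(f)$, with $\lambda_1(f;0)=-\infty$. The regular profile is $\tau(\gamma)=\tau_k(\gamma)=1_{\gamma=e}\mathrm{Id}_k$. For a finite set $F\subset\Lambda$, the profile of $(U(t)v)_{t\in F}$ is
\[
\Phi^F(\gamma)=\big(\Phi(s^{-1}\gamma t)\big)_{s,t\in F}.
\]

For the free groups $\Lambda\in\{A,B,Z\}$, define the entropy
\begin{equation}\label{eq-hfree}
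h_\Lambda(\Phi)=\inf_F\Big\{\ln\det\Phi^F(e)-\sum_{i=1}^n\ln\det\Phi^{F\cap x_i^{-1}F}(e)\Big\}.
\end{equation}
Here $F$ runs over the finite subsets of $\Lambda$ that contain $e$ and are connected by the edges $\{t,x_it\}$. The bracket is $-\infty$ if $\Phi^F(e)$ is singular. A profile on a larger group is first restricted to $\Lambda$. A profile on $Z$ is the Fourier transform of a matrix-valued measure on the circle. If $W$ is the density of its absolutely continuous part with respect to the uniform law, the matrix Szeg\H{o} theorem~\cite{HL} states that
\begin{equation}\label{eq-szego}
h_Z(\Phi)=\int_0^{2\pi}\ln\det W(\alpha)\,\frac{\dx\alpha}{2\pi}.
\end{equation}

Next, fix representatives of the nontrivial cosets $Za$ in $A$ and $Zb$ in $B$. Each element of $\Gamma$ is uniquely $zs_m\cdots s_1$, where $z\in Z$ and the \emph{syllables} $s_j$ are representatives taken alternately from $A$ and $B$. A \emph{tree} is a finite set $T$ of words $s_m\cdots s_1$ that contains $e$ and is closed under deleting the leftmost syllable. Let $T_A$ consist of $e$ and the words of $T$ whose leftmost syllable is not in $A$. Define $T_B$ likewise. For $\Phi=\tau+\vphi$ with $\vphi\in\cP_k(\Gamma)$, set
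\begin{equation}\label{eq-hGamma}
h_T(\Phi)=h_A(\Phi^{T_A})+h_B(\Phi^{T_B})-h_Z(\Phi^T),\qquad h_\Gamma(\Phi)=\inf_Th_T(\Phi).
\end{equation}
This is well defined, since $0\leq h_Z(\Phi^T)<\infty$ by~\eqref{eq-szego}.

\begin{theorem}\label{thm-main}
Let $g\geq2$ and let $f\in M_L(\C[\Gamma])$ be self-adjoint. Then $\lambda_1(U_N(f))$ satisfies an LDP with speed $N$ and good rate function
\begin{equation}\label{eq-rate}
\rate_f(x)=\begin{cases}
+\infty,&x<r_\infty,\\
0,&x=r_\infty,\\
\inf\big\{\Tr\vphi(e)-h_\Gamma(\tau+\vphi):\ \vphi\in\cP_L(\Gamma),\ \lambda_1(f;\vphi)=x\big\},&x>r_\infty.
\end{cases}
\end{equation}
Moreover, $\rate_f(x)>0$ for every $x>r_\infty$.
\end{theorem}

The speed $N$ is the right one. For the sum of the generators and their inverses, Proposition~\ref{prop-rate} shows that the cost of an eigenvalue above $4g-\eps$ is finite and equals $(2g-2)\ln(1/\eps)+\cO(1)$. Our second result is the geometric form of the theorem.

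\begin{theorem}\label{thm-main2}
Let $\Sigma=\Gamma\backslash\mathbb H$ be a closed hyperbolic surface. The smallest eigenvalue of the Laplacian on the flat bundle over $\Sigma$ with holonomy $U_N$ satisfies an LDP with speed $N$ and a good rate function $\rate_\Sigma$. This function vanishes only at $1/4$, is infinite on $(1/4,\infty)$, and satisfies $\inf_{[0,x]}\rate_\Sigma<\infty$ for every $x>0$.
\end{theorem}

\subsection{General Notation}
The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$, and $\tr=N^{-1}\Tr$. All LDPs have speed $N$. A sequence of events is \emph{negligible} if, for every $K$, its probability is eventually at most $\re^{-KN}$. Neighborhoods of profiles are open and depend on finitely many group elements.

We view a $k$-tuple $v$ in $\C^N$ both as an $N\times k$ matrix and as a vector of $\C^k\otimes\C^N$. A profile acts on $M_k(\C[\Lambda])$ as the positive functional $\Phi(f)=\langle v,U(f)v\rangle$. Thus $\tau_k$ is the canonical trace, with $\tau_k(1)=k$. A profile is \emph{tempered on} $\Lambda$ if it extends continuously to $M_k(C^*_r(\Lambda))$. For positive $S\in M_k(C_r^*(\Gamma))$, we put $\tau_S(f)=\tau(Sf)$. Block-diagonal profiles are written $\Phi\oplus\Phi'$.

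The map $\Phi\mapsto\lambda_1(f;\Phi)$ is lower semicontinuous, as a supremum of Rayleigh quotients. Moreover,
\begin{equation}\label{eq-lambda}
\lambda_1(f;\rho(U,v))\leq\lambda_1(U(f)),\qquad\lambda_1(f;\tau+\vphi)=\max\{r_\infty,\lambda_1(f;\vphi)\}.
\end{equation}
The equality holds because $U_{\tau+\vphi}$ contains $U_\tau$ and $U_\vphi$ and is contained in their direct sum.

\section{Outline of the Argument}
We use Gaussian vectors in place of uniform vectors on the sphere. Let $v\in\C^{N\times k}$ have independent centered complex Gaussian entries of variance $1/N$, and let it be independent of the representation. The law of its profile plays the role of the restricted annealed spherical integral of~\cite{GHR1}. These laws are exponentially tight, because the sets $\{\Tr\Phi(e)\leq K\}$ are compact.

For $\Lambda\in\{A,B,Z\}$, let $\P_\Lambda$ be the law of $(X,v)$ with $X$ Haar distributed on $G^n$. Put
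\[
J_\Lambda(\Phi)=\Tr\Phi(e)-k-h_\Lambda(\Phi).
\]
The starting point is essentially due to Austin~\cite{Aus}. Appendix~\ref{app-free} proves it in the form we need.

\begin{lemma}\label{lem-free}
Under $\P_\Lambda$, the profile $\rho(X,v)$ satisfies an LDP with good rate function $J_\Lambda$, which vanishes only at $\tau$. The bracket in~\eqref{eq-hfree} is nonincreasing in $F$.
\end{lemma}

The central step is to glue the two sides of the surface. We do this in Section~\ref{sect-glue}.

\begin{proposition}\label{prop-glue}
Under $\P$, the pair of restrictions of $\rho(U_N,v)$ to $A$ and $B$ satisfies an LDP on the pairs $(\Phi_A,\Phi_B)$ that have a common restriction $\Phi_Z$ to $Z$. The good rate function is infinite if $J_A(\Phi_A)$ or $J_B(\Phi_B)$ is infinite. Otherwise $J_Z(\Phi_Z)<\infty$, and the rate function equals
\[
J_A(\Phi_A)+J_B(\Phi_B)-J_Z(\Phi_Z).
\]
\end{proposition}

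Let $w\in\C^L\otimes\C^N$ be a unit eigenvector for $\lambda_1(U_N(f))$, chosen as a measurable function of $U_N$. An exponentially tight sequence on a Polish space satisfies an LDP with a good rate function along a subsequence~\cite[Lem.~4.1.23]{DZ}. So every subsequence has a further one, which we call \emph{admissible}, along which all of the following satisfy LDPs:
\begin{itemize}
\item the function $\tr U_N(\cdot)$ on $\Gamma$;
\item the profile of $v$ for every $k\geq1$, with rate function $\widetilde J(\Phi)=:\Tr\Phi(e)-k-\widetilde h(\Phi)$;
\item the joint profile of $(v,w)$ for every $k\geq0$, with rate function $\cR$.
\end{itemize}
Along such a subsequence, $\lambda_1(U_N(f))$ satisfies an LDP with good rate function
\begin{equation}\label{eq-Itilde}
\widetilde\rate(x)=\min\{\cR(\vphi):\vphi\in\cP_L(\Gamma),\ \vphi(f)=x\},
\end{equation}
where $\cR$ is taken with $k=0$. The LDP in Theorem~\ref{thm-main} follows if $\widetilde\rate=\rate_f$ for every admissible subsequence. We work along one from now on. Proposition~\ref{prop-glue} and the contraction principle give
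\begin{equation}\label{eq-bethe}
\max\{\widetilde h(\Phi'):\Phi'=\Phi\text{ on }A\cup B\}=\beta(\Phi):=h_A(\Phi)+h_B(\Phi)-h_Z(\Phi),
\end{equation}
where $\beta=-\infty$ if $h_A$ or $h_B$ is $-\infty$. In Section~\ref{sect-entropy} we apply this to larger tuples, and so determine $\widetilde h$ where we need it.

\begin{proposition}\label{prop-entropy}
\textup{(i)} For $\gamma\neq e$ and $\eps>0$, the event $|\tr U_N(\gamma)|\geq\eps$ is negligible.

\textup{(ii)} On profiles of the form $\tau+\vphi$, we have $\widetilde h=h_\Gamma$, and $h_\Gamma$ is additive under $\oplus$.
\end{proposition}

Annealed entropy and outliers are linked by a tilt, which adds a multiple of the top eigenvector to a bulk vector. The resulting profile $\tau_S+\theta\vphi$ corresponds to the matrix $\phi(\theta,x,\Psi)$ of~\cite{GHR1}.

\begin{lemma}\label{lem-tilt}
Let $\Phi\in\cP_k(\Gamma)$ with $k\geq0$, let $\vphi\in\cP_L(\Gamma)$ and $\theta>0$, and let $S\in M_L(C_r^*(\Gamma))$ be positive and invertible. Then
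\[
\widetilde J\big(\Phi\oplus(\tau_S+\theta\vphi)\big)\leq\cR(\Phi\oplus\vphi)+\theta+\tau_L(S-1-\ln S).
\]
For $k=0$, this reads $\widetilde h(\tau_S+\theta\vphi)\geq\tau_L(\ln S)-\cR(\vphi)$.
\end{lemma}

The choice $S=1$ gives the upper bound in Section~\ref{sect-upper}. In Section~\ref{sect-zero} we take $S$ to be a resolvent and obtain the following.

\begin{proposition}\label{prop-positive}
For every self-adjoint $f$ and every $x>r_\infty(f)$, we have, along the full sequence,
\[
\limsup_{N\to\infty}\frac1N\ln\P\big(\lambda_1(U_N(f))\geq x\big)<0.
\]
\end{proposition}

For the lower bound, we must show that a profile which forces an outlier at $x$ does not bring a larger one with it. By additivity and Proposition~\ref{prop-positive}, a larger outlier would have an extra cost. This is the content of Section~\ref{sect-lower}.

\section{Proof of Proposition~\ref{prop-glue} (Gluing of the Annealed Integrals)}\label{sect-glue}
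Given $C=U_N(c)$ and $v$, the profiles on $A$ and $B$ are independent. We show that, on the exponential scale, their conditional laws depend on $(C,v)$ only through the profile on $Z$. We first state the tools.

The eigenvalues of $C\in G$ can be written uniquely as $\re^{\mathrm i\alpha_j(C)}$ with $\alpha_1\leq\dots\leq\alpha_N\leq\alpha_1+2\pi$ and $\sum_j\alpha_j=0$. Define the pseudometric
\[
d(C,C')=\sum_{j=1}^N|\alpha_j(C)-\alpha_j(C')|.
\]
Let $\cB(C,r)$ be its closed balls and $|\cB(C,r)|$ their Haar measures. Let $C_*$ have the equally spaced angles $\alpha_j=\pi(2j-N-1)/N$.

For $\Lambda\in\{A,B\}$, let $\gap(X)$ be the minimum of $\|[X_1,\xi]\|_2^2+\|[X_2,\xi]\|_2^2$ over $\xi\in\fg=\mathfrak{su}(N)$ with $\|\xi\|_2=1$. Set
\[
\Omega_\delta=\big\{X\in G^n:\gap(X)\geq\delta,\ |\Tr u(X)|\leq N^{2/3}\text{ for all }u\neq e\text{ of length at most }\ln^2N\big\}.
\]

\begin{lemma}\label{lem-apriori}
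\textup{(i)} For every $K$ there is $\delta>0$ such that $\P_\Lambda(X\notin\Omega_\delta)\leq\re^{-KN}$ for large $N$.

\textup{(ii)} For Haar distributed $C$, we have $\E\,d(C,C_*)=\cO(\sqrt{\ln N})$, and the event $d(C,C_*)>N^{2/3}$ is negligible.

\textup{(iii)} For all $C,C'\in G$,
\[
\max_j|\alpha_j(C)-\alpha_j(C_*)|^2\leq\frac{8\pi}{N}\,d(C,C_*),\qquad d(C,C')\leq4\pi\,\mathrm{rank}(C-C').
\]
Moreover, $G$ is a union of at most $4^N$ Borel sets of $d$-diameter at most $4\pi$.
\end{lemma}

The second tool says that a condition on the profile hardly affects the spectrum of $c(X)$.

\begin{lemma}\label{lem-decouple}
Let $\Lambda\in\{A,B,Z\}$ and let $O$ be a neighborhood in $\cP_k(\Lambda)$. There is $\ell>0$ such that, for large $N$ and all $C$ and $r$,
\[
\P_\Lambda(O)\,q(r-\ell)\leq\P_\Lambda\big(\rho(X,v)\in O,\ c(X)\in\cB(C,r)\big)\leq\P_\Lambda(O)\,q(r+\ell),
\]
where $\P_\Lambda(O)=\P_\Lambda(\rho(X,v)\in O)$ and $q(r)=\P_\Lambda(c(X)\in\cB(C,r))$.
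\end{lemma}

Both lemmas are proved in the appendix. The third and main tool compares different fibres. It is proved in Section~\ref{sect-compare}.

\begin{lemma}\label{lem-compare}
Let $\Lambda\in\{A,B\}$ and $\delta>0$, and let $O$ be a neighborhood of $\Phi\in\cP_k(\Lambda)$. There are neighborhoods $O'$ of $\Phi$ and $O_Z$ of $\Phi|_Z$ such that, for large $N$,
\[
\nu_C^\Lambda\big(X\in\Omega_\delta,\ \rho(X,v)\in O'\big)\leq\re^{N^{4/5}}\,\nu^\Lambda_{C'}\big(\rho(X,v')\in O\big)
\]
whenever $\rho(C,v),\rho(C',v')\in O_Z$, $\ C,C'\in\cB(C_*,2N^{2/3})$ and $d(C,C')\leq N^{1/10}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop-glue}]
By exponential tightness, it suffices to estimate the probabilities of small neighborhoods of $(\Phi_A,\Phi_B)$. The bound~\eqref{eq-transfer} also holds for events involving $v$. Together with Lemma~\ref{lem-free}, it settles the case where $J_A(\Phi_A)$ or $J_B(\Phi_B)$ is infinite. So assume that both are finite.

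Fix neighborhoods $O_\Lambda$ of $\Phi_\Lambda$ for $\Lambda\in\{A,B\}$, and fix $K>J_A(\Phi_A)+J_B(\Phi_B)$. Take $\delta$ from Lemma~\ref{lem-apriori}(i), and then $O_A'$, $O_B'$ and a common $O_Z$ from Lemma~\ref{lem-compare}. These sets may be shrunk freely. We arrange that the profiles in $O'_\Lambda$ restrict to elements of $O_Z$.

\medskip
\underline{Lower bound.} Let $\mathcal T=\cB(C_*,\ln N)$. By Lemma~\ref{lem-apriori}(ii) and~\eqref{eq-Lq}, we have $\P_\Lambda(c(X)\in\cB(C_*,\ln N-\ell))\to1$ for every fixed $\ell$. Lemmas~\ref{lem-free} and~\ref{lem-decouple} and the choice of $K$ then give
\[
\P_\Lambda\big(\rho(X,v)\in O_\Lambda',\ c(X)\in\mathcal T,\ X\in\Omega_\delta\big)\geq\re^{-NJ_\Lambda(\Phi_\Lambda)-o(N)}.
\]
The left side is the $\P_Z$-integral of $\nu_C^\Lambda(X\in\Omega_\delta,\rho(X,v)\in O'_\Lambda)$ over the set
\[
E=\{(C,v):C\in\mathcal T,\ \rho(C,v)\in O_Z\}.
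\]
Apply Lemma~\ref{lem-compare} at a point of $E$ where the integrand is at least its average. This gives
\[
\nu^\Lambda_{C'}\big(\rho(X,v')\in O_\Lambda\big)\geq\frac{\re^{-NJ_\Lambda(\Phi_\Lambda)-o(N)}}{\P_Z(E)}\qquad\text{for all }(C',v')\in E.
\]
We multiply the bounds for $A$ and $B$, integrate over $E$, and use $\P_Z(E)\leq\P_Z(O_Z)$. The result is
\[
\P(O_A\times O_B)\geq\frac{\re^{-NJ_A(\Phi_A)-NJ_B(\Phi_B)-o(N)}}{\P_Z(O_Z)}.
\]
Shrinking $O_Z$ gives the lower bound, by Lemma~\ref{lem-free}. It also shows that $J_Z(\Phi_Z)<\infty$, since the left side is at most one.

\medskip
\underline{Upper bound.} Let $\mathcal G$ be the set of $C\in\cB(C_*,N^{2/3})$ with $|\cB(C,4\pi)|\geq\re^{-KN}$. By Lemma~\ref{lem-apriori}(ii) and (iii), its complement has Haar measure at most $2\cdot4^N\re^{-KN}$ for large $N$. Choose $\ell$ so that Lemma~\ref{lem-decouple} holds for $O_A$, $O_B$ and $O_Z$.

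Let $C\in\mathcal G$. On $[4\pi,N^{1/10}]$, the nondecreasing function $r\mapsto\ln|\cB(C,r)|$ increases by at most $KN$. So there is $r\in[4\pi+\ell,N^{1/10}]$ with
\[
|\cB(C,r+\ell)|\leq\re^{\cO(N^{9/10})}\,|\cB(C,r-\ell)|.
\]
For every fixed $q$, H\"older's inequality and~\eqref{eq-Lq} also give
\[
\P_\Lambda\big(c(X)\in\cB(C,r+\ell)\big)\leq2\,\re^{KN/q}\,|\cB(C,r+\ell)|.
\]
Now integrate Lemma~\ref{lem-compare} against $\P_Z$ over the pairs $(C',v')$ with $C'\in\cB(C,r)$ and $\rho(C',v')\in O_Z$, and apply Lemma~\ref{lem-decouple} to both sides. Since $q$ is arbitrary, we obtain
\[
\nu_C^\Lambda\big(X\in\Omega_\delta,\ \rho(X,v)\in O'_\Lambda\big)\leq\re^{o(N)}\,\frac{\P_\Lambda(O_\Lambda)}{\P_Z(O_Z)}\,1_{\rho(C,v)\in O_Z},
\]
uniformly in $C\in\mathcal G$ and $v$. We multiply the bounds for $A$ and $B$ and integrate. The exceptional sets are controlled by~\eqref{eq-transfer}, so
\[
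\P(O_A'\times O_B')\leq\re^{o(N)}\,\frac{\P_A(O_A)\,\P_B(O_B)}{\P_Z(O_Z)}+\cO\big(2^N\re^{-KN/2}\big).
\]
The upper bound follows from Lemma~\ref{lem-free} on shrinking $O_A$ and $O_B$ and letting $K\to\infty$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem-compare} (Comparison of Fibres)}\label{sect-compare}
As in Moser's argument for volume forms, we move one fibre onto another by a flow. The point is that its Jacobian is subexponential.

\medskip
\underline{The vector field.} Identify tangent vectors at $C\in G$ with $\fg$ through $\xi\mapsto\xi C$, and do the same on $G^n$. Write $\Ad_u$ for conjugation by $u(X)$. The derivative of $X\mapsto u(X)$ is a map $D_u:\fg^n\to\fg$ whose components are signed sums of operators $\Ad_{u'}$, with $u'$ a prefix of $u$. Put $D=D_c$. Each $x_i$ occurs in $c$ once with each sign, so the $i$-th component of $D$ has the form $\Ad_{u_i}-\Ad_{u_i'}$. With $q_i=u_i'u_i^{-1}$, we get
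\[
\Delta:=DD^*=\sum_{i=1}^n\big(2-\Ad_{q_i}-\Ad_{q_i}^{-1}\big).
\]
The words $q_1$ and $q_2$ are the conjugates of $x_2$ and $x_1^{-1}$ by $x_1x_2$. Hence $\Delta\geq\gap(X)$.

For fixed $\xi\in\fg$, consider the vector field $V_\xi(X)=D^*\Delta^{-1}\xi$. It projects under $X\mapsto c(X)$ to the divergence-free field $C\mapsto\xi C$. Therefore, if $\dot C_t=\xi_tC_t$, the flow of $V_{\xi_t}$ maps the fibre over $C_0$ injectively into the fibre over $C_t$, wherever it is defined. Its Jacobian with respect to the measures $\nu^\Lambda_{C_t}$ is $\exp\int\dv V_{\xi_t}\,\dx t$.

\medskip
\underline{The divergence.} Let $\Omega'$ be defined like $\Omega_{\delta/4}$, with the bound $2N^{2/3}$ on the traces. We claim that on $\Omega'$
\begin{equation}\label{eq-div}
\|V_\xi\|_2\leq2\delta^{-1/2}\|\xi\|_2,\qquad|\dv V_\xi|=\cO\big(N^{2/3}\ln^3N\big)\,\|\xi\|_1 .
\end{equation}
The first bound holds because $\|V_\xi\|_2^2=\langle\xi,\Delta^{-1}\xi\rangle$.

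For the second, note that $M=1-\Delta/(4n)$ is a convex combination of conjugations, that $0\leq M\leq1-\delta/(16n)$, and that $\Delta^{-1}=(4n)^{-1}\sum_{j\geq0}M^j$. We have $\|M^j\xi\|_1\leq\min\{1,\sqrt N\|M\|^j\}\|\xi\|_1$. So $\zeta=\Delta^{-1}\xi$ satisfies $\|\zeta\|_1=\cO(\ln N)\|\xi\|_1$.

The divergence is the trace on $\fg^n$ of the map
\[
\eta\mapsto(\partial_\eta D^*)\zeta-D^*\Delta^{-1}(\partial_\eta\Delta)\zeta,
\]
and $(\partial_\eta\Ad_u)\zeta=-\Ad_u\ad_\zeta\Ad_u^{-1}D_u\eta$. By cyclicity, it is a sum of boundedly many terms
\[
\pm\Tr_\fg\big(\ad_\zeta\Ad_u\Delta^{-\iota}\Ad_{u'}\big),\qquad\iota\in\{0,1\},
\]
with words $u,u'$ of bounded length. Expand $\Delta^{-1}$ in powers of $M$. The powers $j>(\ln N)^{3/2}$ contribute $o(\|\zeta\|_1)$ in total, since the $j$-th is at most $2N^2\|M\|^j\|\zeta\|_1$. Each remaining power gives a convex combination of terms
\[
\Tr_\fg(\ad_\zeta\Ad_u)=\Tr(\zeta Y)\Tr(Y^*)-\Tr(Y)\Tr(\zeta Y^*),\qquad Y=u(X),
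\]
with $u$ of length at most $\ln^2N$. This expression vanishes for $u=e$. For $u\neq e$ its modulus is at most $4N^{2/3}\|\zeta\|_1$. This proves~\eqref{eq-div}.

\medskip
\underline{The path.} Choose $O'$ and $0<\eps<\min\{1,\sqrt\delta/4\}$ such that $\rho(X,v)\in O'$, $\|X-X''\|_2\leq\eps$ and $\|v-v''\|_2\leq\eps$ together imply $\rho(X'',v'')\in O$. For large $N$, the $\eps$-neighborhood of $\Omega_\delta$ lies in $\Omega'$. Indeed, $\sqrt{\gap}$ changes by at most $2\eps$, and the traces change by at most $\eps\sqrt N\ln^2N$.

Both sides of the lemma are invariant under unitary changes of basis, applied separately to $(C,v)$ and $(C',v')$. So we may take $C$ and $C'$ diagonal, with ordered angles. Interpolating the angles linearly joins $C$ to $C'$ within $G$. This path has trace-norm length at most $N^{1/10}$. By Lemma~\ref{lem-apriori}(iii), each angle moves by $\cO(N^{-1/6})$, so its Hilbert--Schmidt length tends to zero.

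Next, cut the circle into $m$ equal arcs whose endpoints are not atoms of the measure of $\Phi|_Z$. Let $P_1,\dots,P_m$ be the corresponding spectral projections of $C'$. If $O_Z$ is small enough in terms of $m$ and $\eps$, and $N$ is large, then
\[
\sum_{j=1}^m\big\|(v^*P_jv)^{1/2}-(v'^*P_jv')^{1/2}\big\|_2^2\leq\eps^2,
\]
because both $\rho(C',v)$ and $\rho(C',v')$ are close to $\Phi|_Z$. For $a,b\in\C^{N\times k}$, the minimum of $\|Ya-b\|_2^2$ over unitaries $Y$ of the span of their columns is
\[
\|a\|_2^2+\|b\|_2^2-2\|ab^*\|_1\leq\big\|(a^*a)^{1/2}-(b^*b)^{1/2}\big\|_2^2.
\]
Hence there is a skew-Hermitian $H=\sum_jH_j$, with $H_j=P_jH_jP_j$ of rank at most $2k$ and norm at most $\pi$, such that $\|v-\re^{-H}v'\|_2\leq\eps$. On the range of $P_j$, the matrix $C'$ is within $\pi/m$ of a scalar. Therefore
\[
\|[H,C']\|_1=\cO(k),\qquad\|[H,C']\|_2=\cO\big(\sqrt{k/m}\big).
\]
These are the two lengths of the path $t\mapsto\re^{-tH}C'\re^{tH}$ from $C'$ to $C''=\re^{-H}C'\re^H$.

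Fix $m$ so large that the concatenated path from $C$ to $C''$ has Hilbert--Schmidt length less than $\eps\sqrt\delta/2$ for large $N$. By~\eqref{eq-div}, the flow started in $\Omega_\delta$ moves by less than $\eps$, and so it stays in $\Omega'$. The logarithm of its Jacobian is $\cO(N^{2/3+1/10}\ln^3N)=o(N^{4/5})$. It maps the set on the left side of the lemma into $\{X:c(X)=C'',\ \rho(X,\re^{-H}v')\in O\}$. Conjugating by $\re^H$ completes the proof.\qed

\section{Proof of Proposition~\ref{prop-entropy} (Entropy of the Surface Group)}\label{sect-entropy}
We recover the profile of a tuple on $\Gamma$ from the profiles of a larger tuple on $A$ and $B$. This device, and the form of~\eqref{eq-hGamma}, are modelled on Bowen's $f$-invariant~\cite{Bow}. We describe operations on profiles through the underlying vectors.

\begin{lemma}\label{lem-rules}
Let $h=h_\Lambda$ with $\Lambda\in\{A,B,Z\}$, or let $h=\widetilde h$ and $\Lambda=\Gamma$. Then $h$ is upper semicontinuous, and the following hold.
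\begin{itemize}
\item[(a)] Replacing $v_i$ by $v_i+\kappa U(\gamma)v_j$, with $j\neq i$, $\kappa\in\C$ and $\gamma\in\Lambda$, leaves $h$ unchanged. Replacing $v_i$ by $\eps v_i$, with $\eps>0$, adds $\ln\eps^2$.
\item[(b)] Deleting a vector of norm one does not decrease $h$.
\item[(c)] For free $\Lambda$, $h$ is additive under $\oplus$. If all $\Phi(e)_{ii}>0$, then $h(\Phi)\leq\sum_i\ln\Phi(e)_{ii}$, and the inequality is strict if some $\Phi(\gamma)_{ij}$ with $i\neq j$ is nonzero.
\item[(d)] For free $\Lambda$ and a diagonal matrix $D\geq0$, we have $h(\Phi+\eps^2D\tau)\to h(\Phi)$ as $\eps\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Semicontinuity holds because $J_\Lambda$ and $\widetilde J$ are rate functions. The density of $v$ is $(N/\pi)^{Nk}\re^{-N\|v\|_2^2}$. So $h(\Phi)$ is the exponential growth rate of $(N/\pi\re)^{Nk}$ times the expected Lebesgue volume of the tuples with profile near $\Phi$. The operations in (a) induce homeomorphisms of $\cP_k(\Lambda)$ and have Jacobians $1$ and $\eps^{2N}$. This gives (a). Part (b) is the contraction principle.

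Additivity holds because~\eqref{eq-hfree} is a decreasing limit of additive quantities. After rescaling to unit vectors, the inequality in (c) says that $J_\Lambda\geq0$, with equality only at $\tau$.

For (d), start from a tuple $(v,y)$ with profile $\Phi\oplus\tau$. Replace $v$ by $v+\eps yD^{1/2}$ and delete $y$. By (a)--(c), $h(\Phi+\eps^2D\tau)\geq h(\Phi)$. Upper semicontinuity gives the other direction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-entropy}(i)]
Let $\sigma$ be a point of finite rate $K$ for $\tr U_N(\cdot)$. It is a positive definite class function with $\sigma(e)=1$. It suffices to show that $\sigma=\tau_1$.

By Chebyshev's inequality, given $U_N$, the profile of $v$ is close to $\tr U_N(\cdot)\,\mathrm{Id}_k$ with probability tending to one. Hence
\begin{equation}\label{eq-allk}
\widetilde h(\sigma\,\mathrm{Id}_k)\geq-K\qquad\text{for every }k.
\end{equation}
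Suppose that $\sigma(\gamma)\neq0$ for some $\gamma\neq e$, and choose $\gamma$ with the least number $m$ of syllables. By Lemma~\ref{lem-apriori}(i) and~\eqref{eq-transfer}, $\gamma\notin A\cup B$, so $m\geq2$. Write $\gamma=s_m\cdots s_1$, with factors alternately in $A\setminus Z$ and $B\setminus Z$.

Let $(y_0,\dots,y_{m-1})$ have profile $\sigma\,\mathrm{Id}_m$, and let $\Phi$ be the profile of
\[
v_0=y_0,\qquad v_j=U(s_j)v_{j-1}+y_j\quad(1\leq j<m).
\]
Since $\sigma$ is a class function, $\langle v_i,U(z)v_j\rangle=(i+1)\,\sigma(zs_j\cdots s_{i+1})$ for $i\leq j$ and $z\in Z$. By the minimality of $m$, this vanishes unless $i=j$ and $z=e$. Thus $h_Z(\Phi)=\ln m!$.

For $\Lambda\in\{A,B\}$, replace $v_j$ by $y_j$ whenever $s_j\in\Lambda$. Lemma~\ref{lem-rules}(a) and (c) give
\[
h_\Lambda(\Phi)\leq\sum_{1\leq j<m,\ s_j\notin\Lambda}\ln(j+1).
\]
The inequality is strict for the group that contains $s_m$. Indeed, for that group $v_0$ and $v_{m-1}$ are both kept, and $\langle v_0,U(s_m)v_{m-1}\rangle=\sigma(\gamma)\neq0$. Therefore $\beta(\Phi)<0$. On the other hand, \eqref{eq-allk}, Lemma~\ref{lem-rules}(a) and~\eqref{eq-bethe} give $-K\leq\widetilde h(\Phi^{\oplus l})\leq l\,\beta(\Phi)$ for every $l$. This is a contradiction.
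\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-entropy}(ii)]
Let $\Phi=\tau+\vphi\in\cP_k(\Gamma)$. Fix a tree $T$ and put $l=k(|T|-1)$. Given $(U_N,v)$, further Gaussian vectors are with high probability almost orthogonal to any fixed translates of $v$. By (i), their own profile is then close to $\tau$ outside a negligible event. Together with Lemma~\ref{lem-rules}(b), this gives $\widetilde h(\Phi\oplus\tau_l)=\widetilde h(\Phi)$.

Take $k$-tuples $v_e$ and $y_t$, for $t\in T\setminus\{e\}$, with joint profile $\Phi\oplus\tau_l$. For $st\in T$ with leftmost syllable $s$, define recursively
\begin{equation}\label{eq-noise}
v_{st}=U(s)v_t+\eps y_{st}.
\end{equation}
Let $\Phi_\eps$ be the profile of $(v_t)_{t\in T}$. By Lemma~\ref{lem-rules}(a),
\begin{equation}\label{eq-jac}
\widetilde h(\Phi_\eps)=\widetilde h(\Phi)+l\ln\eps^2.
\end{equation}

Explicitly, $v_t=U(t)v_e+\eps\sum_{t'}U(tt'^{-1})y_{t'}$, where $t'$ runs over the nonempty suffixes of $t$. Let $D$ be the diagonal matrix that records the number of syllables of $t$. The cosets $Zt$, $t\in T$, are distinct. So $\Phi_\eps=\Phi^T+\eps^2D\tau$ on $Z$.

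To compute $h_A(\Phi_\eps)$, use~\eqref{eq-noise} to replace $v_t$ by $y_t$ for all $t\notin T_A$. The cosets $At$, $t\in T_A$, are distinct. Also, $tt'^{-1}\notin A$ whenever $t'\notin T_A$ is a suffix of $t\in T_A$. So the new tuple has profile $(\Phi^{T_A}+\eps^2D\tau)\oplus\tau$ on $A$, with $D$ restricted to $T_A$. The same holds for $B$. Since $|T\setminus T_A|+|T\setminus T_B|=|T|-1$, Lemma~\ref{lem-rules} yields
\begin{equation}\label{eq-limit}
\lim_{\eps\to0}\big(\beta(\Phi_\eps)-l\ln\eps^2\big)=h_T(\Phi).
\end{equation}
Together with~\eqref{eq-bethe} and~\eqref{eq-jac}, this proves $\widetilde h(\Phi)\leq h_T(\Phi)$.

Conversely, by~\eqref{eq-bethe} there is a tuple $(v'_t)_{t\in T}$, in some representation $U'$, whose profile agrees with $\Phi_\eps$ on $A\cup B$ and has entropy $\widetilde h$ equal to $\beta(\Phi_\eps)$. Define $y'_t$ by~\eqref{eq-noise}. The norms of these vectors depend only on the profile on $A\cup B$, so they equal one. By Lemma~\ref{lem-rules}(a) and (b), the profile $\Phi'$ of $v_e'$ satisfies
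\[
\widetilde h(\Phi')\geq\beta(\Phi_\eps)-l\ln\eps^2.
\]
Moreover, $v_t'=U'(t)v_e'+\cO_T(\eps)$, and the Gram matrix between $v_e'$ and $U'(z)v_t'$ is $\Phi(zt)$ for $z\in Z$. So $\Phi'=\Phi+\cO_T(\eps)$ on $ZT$.

Now let $T_j$ be increasing trees with $\bigcup_jZT_j=\Gamma$, and let $\eps_j\to0$ fast enough. The corresponding profiles $\Phi'$ converge to $\Phi$. Upper semicontinuity and~\eqref{eq-limit} give
\[
\limsup_jh_{T_j}(\Phi)\leq\widetilde h(\Phi)\leq\inf_Th_T(\Phi).
\]
Thus $\widetilde h(\Phi)=h_\Gamma(\Phi)=\lim_jh_{T_j}(\Phi)$. Additivity follows because each $h_T$ is additive.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}: LDP Upper Bound}\label{sect-upper}
\begin{proof}[Proof of Lemma~\ref{lem-tilt}]
We may assume that $\cR(\Phi\oplus\vphi)<\infty$, so that $\Tr\vphi(e)=1$. By norm approximation and the lower semicontinuity of $\widetilde J$, we may also assume that $S=P^*P+\eta$ with $P\in M_L(\C[\Gamma])$ and $\eta>0$. The spectrum of $U_N(S)$ then lies in a fixed compact subset of $(0,\infty)$.

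Consider the event that the profile of $(v,w)$ is near $\Phi\oplus\vphi$ and that $\tr U_N(\cdot)$ is near $\tau_1$. By Proposition~\ref{prop-entropy}(i), its probability is at least $\re^{-N\cR(\Phi\oplus\vphi)-o(N)}$. Let $v'$ be a further Gaussian $L$-tuple. Given $(U_N,v)$ in this event, tilt the law of $v'$ to the Gaussian law with mean $\sqrt\theta\,w$ and covariance $U_N(S)/N$. The logarithm of the density of this tilt, divided by $N$, is
\[
\|v'\|^2-\big\langle v'-\sqrt\theta w,\ U_N(S)^{-1}(v'-\sqrt\theta w)\big\rangle-\frac1N\ln\det U_N(S).
\]
Under the tilted law, Chebyshev's inequality shows that two things hold with probability tending to one. This quantity is near $\theta+\tau_L(S-1-\ln S)$, and the profile of $(v,v')$ is near $\Phi\oplus(\tau_S+\theta\vphi)$. The errors vanish as the initial neighborhoods shrink. Undoing the tilt proves the lemma.
\end{proof}

We now show that $\widetilde\rate\geq\rate_f$. By Proposition~\ref{prop-entropy}(i), the spectral measure of $U_N(f)$ lies in any given neighborhood of its limit outside a negligible event. The support of the limit contains $r_\infty$, since $\tau$ is faithful on $M_L(C_r^*(\Gamma))$. Hence $\widetilde\rate(x)=\infty$ for $x<r_\infty$.

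Let $x>r_\infty$ with $\widetilde\rate(x)<\infty$, and let $\vphi$ attain the minimum in~\eqref{eq-Itilde}. The profile of $w$ always lies in the closed set defined by $\Tr\vphi(e)=1$ and $\lambda_1(f;\vphi)\leq\vphi(f)$. So the minimizer lies there too, and $\lambda_1(f;\theta\vphi)=x$ for every $\theta>0$. Proposition~\ref{prop-entropy}(ii) and Lemma~\ref{lem-tilt} with $S=1$ give
\[
\rate_f(x)\leq\theta-h_\Gamma(\tau+\theta\vphi)\leq\theta+\widetilde\rate(x).
\]
Letting $\theta\to0$ concludes the argument.

\section{Proof of Proposition~\ref{prop-positive} (Outliers Have a Positive Cost)}\label{sect-zero}
Lemma~\ref{lem-tilt} shows that an eigenvector of zero cost cannot lower the entropy of a resolvent profile. We show that an outlier does lower it, by differentiating $\beta$. Let $E_\Lambda:M_L(C_r^*(\Gamma))\to M_L(C_r^*(\Lambda))$ be the canonical conditional expectation. The first lemma is a form of operator-valued subordination~\cite{Voi}. Its determinant identity is analogous to the formula of~\cite{BBGSS} for trees.

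\begin{lemma}\label{lem-schur}
Let $Q\in M_L(\C[\Gamma])$ be supported on $A\cup B$, and be positive and invertible in $M_L(C_r^*(\Gamma))$. Put $M_\Lambda=E_\Lambda(Q^{-1})$. There are $\Sigma_A,\Sigma_B\in M_L(C_r^*(Z))$ such that
\begin{equation}\label{eq-schur}
M_A^{-1}=E_AQ-\Sigma_B,\qquad M_B^{-1}=E_BQ-\Sigma_A,\qquad M_Z^{-1}=E_ZQ-\Sigma_A-\Sigma_B.
\end{equation}
Moreover, $\tau(\ln M_A)+\tau(\ln M_B)-\tau(\ln M_Z)=-\tau(\ln Q)$.
\end{lemma}

\begin{proof}
Let $Q$ act on $\C^L\otimes\ell^2(\Gamma)$ by left convolution. The compression of $Q^{-1}$ to $\C^L\otimes\ell^2(\Lambda)$ is $M_\Lambda$. Split $\Gamma=Z\sqcup\Gamma^A\sqcup\Gamma^B$ according to the rightmost syllable. The operator $Q$ has no entries between $\Gamma^A$ and $\Gamma^B$. The Schur complement formula therefore gives the third identity, with $\Sigma_\Lambda$ the contribution of $\Gamma^\Lambda$. This operator commutes with right translations by $Z$, so it is a convolution operator.

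Similarly, $\Gamma\setminus A$ is the disjoint union of the sets $\Gamma^Ba$ over the cosets $Za\subset A$. The operator $Q$ connects $\Gamma^Ba$ only to itself and to $Za$. This gives the first identity, and the second is symmetric. Applying $E_Z$ to these two identities shows that $\Sigma_A,\Sigma_B\in M_L(C^*_r(Z))$.

In particular, $M_A^{-1}+M_B^{-1}-M_Z^{-1}=Q$. Now replace $Q$ by $Q+t$, with $t\geq0$. The derivative of $\tau(\ln M_\Lambda)$ in $t$ is $-\tau(M_\Lambda^{-1}(Q+t)^{-2})$. So both sides of the determinant identity have derivative $-\tau((Q+t)^{-1})$. Their difference tends to zero as $t\to\infty$.
\end{proof}

\begin{lemma}\label{lem-derivative}
Let $Q$ be as in Lemma~\ref{lem-schur}, and let $\vphi\in\cP_L(\Gamma)$ be tempered on $A$ and on $B$. As $\theta\downarrow0$,
\[
\beta(\tau_{Q^{-1}}+\theta\vphi)\leq-\tau(\ln Q)+\theta\vphi(Q)+o(\theta).
\]
\end{lemma}

\begin{proof}
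Write $\Phi=\tau_{Q^{-1}}+\theta\vphi$. For $\Lambda\in\{A,B\}$ and positive invertible $Y\in M_L(C^*_r(\Lambda))$, we claim that\begin{equation}\label{eq-gauss}
h_\Lambda(\Phi)\leq\Phi(Y)-L-\tau(\ln Y).
\end{equation}
Since $\Phi$ is tempered on $\Lambda$, it suffices to treat $Y=P^*P+\eta$ with $P$ a polynomial and $\eta>0$. Then
\[
\int\re^{-N\langle v,Y(X)v\rangle}\dx v=(\pi/N)^{NL}\det Y(X)^{-1}.
\]
By Lemma~\ref{lem-apriori}(i), the Haar expectation of $\det Y(X)^{-1}$ is $\re^{-N\tau(\ln Y)+o(N)}$. Restricting the integral to profiles near $\Phi$ gives~\eqref{eq-gauss}. The choice $Y=M_B^{-1}$ yields
\begin{equation}\label{eq-dB}
h_B(\Phi)\leq\tau(\ln M_B)+\theta\vphi(M_B^{-1}).
\end{equation}
Let $\vphi_s$ be the singular part of the measure of $\vphi|_Z$. By~\eqref{eq-szego} and dominated convergence,
\begin{equation}\label{eq-dZ}
h_Z(\Phi)=\tau(\ln M_Z)+\theta\big(\vphi(M_Z^{-1})-\vphi_s(M_Z^{-1})\big)+o(\theta).
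\end{equation}

We compensate for the singular term on the side of $A$. Choose continuous functions $0\leq\chi_j\leq1$ on the circle whose supports have normalized Lebesgue measure $\eta_j\to0$, and which converge to one in $L^1(\Tr\vphi_s)$. View them as functions of $c$.

Let $a\in A\setminus Z$. Since $c$ is not a proper power, $c$ and $aca^{-1}$ do not commute, so they freely generate a free subgroup of $A$. Their spectral projections are therefore free. The product of two free projections of trace $\eta$ has norm at most $2\sqrt\eta$ (see~\cite{VDN}). Hence $\|\chi_ja\chi_j\|\leq2\sqrt{\eta_j}$. As $E_ZM_A=M_Z$, norm approximation gives $\|\chi_j(M_A-M_Z)\chi_j\|\to0$. Since $\chi_j$ commutes with $M_Z$, it follows that
\[
\limsup_j\big\|M_Z^{-1/2}\chi_jM_A^{1/2}\big\|\leq1.
\]
So for fixed $\kappa\in(0,1)$ and large $j$, the elements $Y_j=M_A^{-1}-\kappa\chi_jM_Z^{-1}\chi_j$ have spectra in a fixed compact subset of $(0,\infty)$. They converge to $M_A^{-1}$ in $L^2(\tau)$, while $\vphi(Y_j)\to\vphi(M_A^{-1})-\kappa\vphi_s(M_Z^{-1})$. Insert $Y_j$ in~\eqref{eq-gauss}, and let $j\to\infty$ and then $\kappa\to1$. This gives
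\begin{equation}\label{eq-dA}
h_A(\Phi)\leq\tau(\ln M_A)+\theta\big(\vphi(M_A^{-1})-\vphi_s(M_Z^{-1})\big).
\end{equation}
The extensions of $\vphi$ to $M_L(C_r^*(A))$ and $M_L(C_r^*(B))$ agree on $M_L(C_r^*(Z))$. Thus~\eqref{eq-schur} gives $\vphi(M_A^{-1})+\vphi(M_B^{-1})-\vphi(M_Z^{-1})=\vphi(Q)$. Combining \eqref{eq-dB}--\eqref{eq-dA} with the determinant identity proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-positive}]
Suppose first that $f$ is supported on $A$ or on $B$. For independent Haar unitaries, norms of polynomials with matrix coefficients converge almost surely to their norms in the regular representation~\cite{CM}. The largest eigenvalue is Lipschitz in the unitaries, uniformly in $N$. The claim therefore follows from~\eqref{eq-conc}, the coupling with $\mathrm{SU}(N)$ stated after it, and~\eqref{eq-transfer}.

In general, suppose that the claim fails for $f$ and $x$. Then, along some admissible subsequence, there is a profile $\vphi$ with
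\[
\cR(\vphi)=0,\qquad\Tr\vphi(e)=1,\qquad\vphi(f)\geq x.
\]
For every self-adjoint $f'$ for which the proposition is already known, we have
\begin{equation}\label{eq-inherit}
\lambda_1(f';\vphi)\leq r_\infty(f').
\end{equation}
Otherwise $\vphi$ would lie in an open set $\{\lambda_1(f';\cdot)>x'\}$ with $x'>r_\infty(f')$. By~\eqref{eq-lambda}, the event $\lambda_1(U_N(f'))>x'$ would then have probability $\re^{-o(N)}$ along the subsequence. In particular, $\vphi$ is tempered on $A$ and on $B$.

Assume next that $f$ is supported on $A\cup B$. Take $Q=y-f$ with $r_\infty<y<x$, so that $\vphi(Q)<0$. Lemma~\ref{lem-tilt}, \eqref{eq-bethe} and Lemma~\ref{lem-derivative} give
\[
-\tau(\ln Q)\leq\widetilde h(\tau_{Q^{-1}}+\theta\vphi)\leq-\tau(\ln Q)+\theta\vphi(Q)+o(\theta).
\]
This is false for small $\theta>0$, which proves the proposition for such $f$.

For general $f$ we use Pisier's linearization argument~\cite{Pis}. We now have~\eqref{eq-inherit} for all $f'$ supported on $A\cup B$, with coefficients of any size. So $\gamma\mapsto U_\vphi(\gamma)$ defines a unital completely positive map on the span of $A\cup B$ in $C_r^*(\Gamma)$. By Arveson's theorem, it extends to such a map on $C_r^*(\Gamma)$. The extension sends the generators to unitaries, so they lie in its multiplicative domain, and it is a $*$-homomorphism extending $U_\vphi$. Hence $\vphi(f)\leq r_\infty<x$, a contradiction.
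\end{proof}

\section{Proof of Theorem~\ref{thm-main}: LDP Lower Bound}\label{sect-lower}
By Proposition~\ref{prop-positive} and Section~\ref{sect-upper}, $\widetilde\rate$ is positive away from $r_\infty$. Hence $\widetilde\rate(r_\infty)=0$. It remains to show that $\widetilde\rate(x)\leq\rate_f(x)$ for $x>r_\infty$.

Let $\vphi\in\cP_L(\Gamma)$ satisfy $\lambda_1(f;\vphi)=x$, and put $\Phi=\tau+\vphi$. By Proposition~\ref{prop-entropy}(ii), $\widetilde J(\Phi)=\Tr\vphi(e)-h_\Gamma(\Phi)$. We may assume that this is finite. By the contraction principle, there is a joint profile $\Psi\in\cP_{2L}(\Gamma)$ with first diagonal block $\Phi$ and $\cR(\Psi)=\widetilde J(\Phi)$. Let $\psi$ be its second diagonal block, and put $y=\psi(f)$. Then $\widetilde\rate(y)\leq\widetilde J(\Phi)$, so it suffices to prove that $y=x$.

The joint profile of $(v,w)$ always satisfies the closed conditions
\[
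\Tr\psi(e)=1,\qquad\psi(f^2)=\psi(f)^2,\qquad\lambda_1(f;\Psi)\leq\psi(f).
\]
Since $\cR(\Psi)<\infty$, so does $\Psi$. Thus its second block is the profile of a unit eigenvector of $U_\Psi(f)$ with eigenvalue $y$. Also $y\geq\lambda_1(f;\Phi)=x$, by~\eqref{eq-lambda}.

Suppose that $y>x$. The first block generates a subrepresentation $U_\Phi$ of $U_\Psi$, in which $f$ has no spectrum above $x$. The eigenvector is therefore orthogonal to it, and $\Psi=\Phi\oplus\psi$. By Proposition~\ref{prop-entropy}(ii) and Lemma~\ref{lem-tilt} with $S=1$, for every $\theta>0$,
\[
\widetilde J(\Phi)+\widetilde J(\tau+\theta\psi)=\widetilde J\big(\Phi\oplus(\tau+\theta\psi)\big)\leq\widetilde J(\Phi)+\theta.
\]
The profiles $\tau+\theta\psi$ lie in the open set $\{\lambda_1(f;\cdot)>x\}$, so the infimum of $\widetilde J$ over this set is zero. By~\eqref{eq-lambda}, $\P(\lambda_1(U_N(f))>x)=\re^{-o(N)}$ along the subsequence. This contradicts Proposition~\ref{prop-positive}. Hence $y=x$, and Theorem~\ref{thm-main} is proved.\qed

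\section{Discussion of the Rate Function}
The Euler characteristic of the surface governs the cost of an almost invariant vector.

\begin{proposition}\label{prop-rate}
Let $f=\sum_{i=1}^g(a_i+a_i^{-1}+b_i+b_i^{-1})$. As $\eps\to0$,
\[
\inf_{x\geq4g-\eps}\rate_f(x)=(2g-2)\ln(1/\eps)+\cO(1).
\]
\end{proposition}

\begin{proof}
Let $\vphi$ be the profile of a unit vector with $\vphi(f)\geq4g-\eps$, and let $v$ have profile $\Phi=\tau+\vphi/\eps$. Then $\|v\|^2\geq1/\eps$, and $\|U(s)v-v\|^2\leq3$ for each generator $s$. Take $F=\{e,x_1,\dots,x_n\}$ in~\eqref{eq-hfree}. Hadamard's inequality gives
\[
h_\Lambda(\Phi)\leq(1-n)\ln(1/\eps)+n\ln3,\qquad\Lambda\in\{A,B\}.
\]
Since $h_Z(\Phi)\geq0$, Lemma~\ref{lem-tilt} and~\eqref{eq-bethe} yield $\cR(\vphi)\geq(2g-2)\ln(1/\eps)-2g\ln3$. By~\eqref{eq-Itilde}, this is the lower bound.

For the upper bound, we use Haagerup's positive definite functions $\gamma\mapsto r^{|\gamma|}$ on a free group, with $0<r<1$. When $F$ is a ball, the matrices in~\eqref{eq-hfree} have entries $r^{\mathrm{dist}(s,t)}$, indexed by subtrees of the Cayley graph. For a subtree with $m$ vertices the determinant is $(1-r^2)^{m-1}$. As $\sum_i|F\cap x_i^{-1}F|=|F|-1$, we get $J_\Lambda=-n\ln(1-r^2)$. Take $r=\re^{-\eps/4}$ on $A$ and $r=\re^{-\eps/(4g-4)}$ on $B$. Both profiles restrict to the one with $r=\re^{-\eps}$ on $Z$.

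Put $Y=4g-U_N(f)\geq0$. By Proposition~\ref{prop-glue}, the event
\[
E=\{\langle v,Yv\rangle<3\eps\|v\|^2,\ \|v\|^2<2\}
\]
has probability at least $\eps^{(2g-1)N}\re^{-\cO(N)}$. It implies $\lambda_1(U_N(f))\geq4g-3\eps$. On the other hand, Markov's inequality gives $\P(E\mid U_N)\leq\re^{6N}\det(1+Y/\eps)^{-1}$. Since $\Gamma$ is not amenable, $r_\infty<4g$. By Proposition~\ref{prop-entropy}(i), the last bound is therefore at most $\eps^N\re^{\cO(N)}$ outside a negligible event. The implied constants do not depend on $\eps$. Hence
\[
\P\big(\lambda_1(U_N(f))\geq4g-3\eps\big)\geq\eps^{(2g-2)N}\re^{-\cO(N)},
\]
and Theorem~\ref{thm-main} gives the upper bound.
\end{proof}

\begin{remark}
For some $f$, such as $a_1+a_1^{-1}$, no outlier is possible and $\rate_f$ is infinite away from $r_\infty$. We do not prove that $\rate_f$ is monotone or continuous on $(r_\infty,\infty)$, and the argument uses neither property.
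\end{remark}

\section{Changes for the Laplacian}
\begin{proof}[Proof of Theorem~\ref{thm-main2}]
Let $\mathcal D$ be a relatively compact fundamental domain, and let $p$ be the heat kernel of $\mathbb H$ at time one. Let $K_\gamma$ be the compact operator on $L^2(\mathcal D)$ with kernel $p(z,\gamma z')$. The Gaussian decay of $p$ gives $\sum_\gamma\|K_\gamma\|<\infty$.

For a unitary representation $U$, the heat operator of the associated bundle is $\sum_\gamma K_\gamma\otimes U(\gamma)$. Its norm is $\re^{-\lambda_{\min}(U)}$, where $\lambda_{\min}(U)$ is the bottom of the spectrum of the Laplacian. This norm is $\re^{-1/4}$ for the regular representation and $1$ for the trivial one. Comparison with the Dirichlet problem on a small disc bounds $\lambda_{\min}(U)$ above, uniformly in $U$.

Truncate the sum and compress to a finite-dimensional subspace of $L^2(\mathcal D)$. This produces self-adjoint elements $f_j\in M_{L_j}(\C[\Gamma])$ with
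\[
\sup_U\big|\re^{-\lambda_{\min}(U)}-\lambda_1(U(f_j))\big|\leq1/j.
\]
A weak LDP passes to the limit of exponentially good approximations~\cite[Thm.~4.2.16]{DZ}, and all variables here lie in a fixed compact set. So $\re^{-\lambda_{\min}(U_N)}$, and hence $\lambda_{\min}(U_N)$, satisfies an LDP with a good rate function.

Fix $\eps>0$ and apply Theorem~\ref{thm-main} to $f_j$ with $j$ large. The event $\lambda_{\min}\leq1/4-\eps$ is then exponentially unlikely, and the event $\lambda_{\min}\geq1/4+\eps$ is negligible. Finally, fix $x>0$. If a unit vector is sufficiently close to invariant under the generators, then testing the heat operator on its product with the constant function gives $\lambda_{\min}\leq x$. By Proposition~\ref{prop-rate}, such a vector exists with probability at least $\re^{-\cO(N)}$.
\end{proof}

\appendix
\section{Additional Proofs}
\subsection{Proof of Lemmas~\ref{lem-free} and~\ref{lem-decouple} (Free Groups)}\label{app-free}
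The Wishart matrix $\Phi(e)=v^*v$ has density proportional to $\det\Phi(e)^{N-k}\re^{-N\Tr\Phi(e)}$. So it satisfies an LDP with good rate function $\Tr\Phi(e)-k-\ln\det\Phi(e)$.

Fix $F$ as in~\eqref{eq-hfree}. Starting from $v$, reveal the vectors $t(X)v_j$, $t\in F$, one at a time along the edges of $F$. For large $N$ they are almost surely linearly independent. At each stage, $X_i$ is known on a subspace $V_i$. Conditionally on the past, the $X_i$ are independent and uniform subject to these restrictions.

Suppose that the next vector is $y'=X_iy$; a step with $X_i^{-1}$ is symmetric. Then $y'$ is a known vector of $X_iV_i$ plus $\mathrm{dist}(y,V_i)\,\omega$, where $\omega$ is a uniform unit vector orthogonal to $X_iV_i$. Let $W$ be the span of the vectors revealed so far. Let $z$ be the coordinate vector of the projection of $\omega$ onto $W\ominus X_iV_i$, in the Gram--Schmidt basis. It is independent of the past, and its density on the open unit ball is proportional to $(1-\|z\|^2)^{N-\cO(1)}$. So it satisfies an LDP with good rate function
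\[
-\ln(1-\|z\|^2)=\ln\mathrm{dist}(y,V_i)^2-\ln\mathrm{dist}(y',W)^2.
\]
Squared distances are ratios of Gram determinants. The sum of these rates over all steps therefore telescopes to
\[
\sum_i\ln\det\Phi^{F\cap x_i^{-1}F}(e)-\ln\det\Phi^F(e)+\ln\det\Phi(e).
\]
A nonsingular matrix $\Phi^F(e)$ and the data consisting of $\Phi(e)$ and all the $z$ determine each other continuously. By the contraction principle, $\Phi^F(e)$ satisfies an LDP whose rate function is $\Tr\Phi(e)-k$ minus the bracket in~\eqref{eq-hfree}. This rate function is nondecreasing in $F$, again by contraction. It vanishes only when $\Phi(e)=\mathrm{Id}$ and all $z=0$, that is, when $\Phi^F(e)=\mathrm{Id}$. The Dawson--G\"artner theorem completes the proof of Lemma~\ref{lem-free}.

For Lemma~\ref{lem-decouple}, take $F$ large enough to determine $O$. Let $X^0$ be a Haar tuple independent of the revealed vectors. Choose $T_i\in G$, as a measurable function of the revealed vectors and of $X^0_i|_{V_i}$, such that $T_iX_i^0=X_i$ on $V_i$ and $\mathrm{rank}(T_i-\mathrm{Id})\leq2k|F|+1$. The conditional law of $T_iX_i^0$ is invariant under right multiplication by $\mathrm{SU}(V_i^\perp)$, so it is the conditional law of $X_i$. We may thus take $X_i=T_iX_i^0$. Then $c(X)-c(X^0)$ has bounded rank, and Lemma~\ref{lem-apriori}(iii) gives $d(c(X),c(X^0))\leq\ell$ for a constant $\ell$. As $X^0$ is independent of the event $\rho(X,v)\in O$, the lemma follows.\qed

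\subsection{Proof of Lemma~\ref{lem-apriori} (A Priori Estimates)}
We use the following facts from~\cite{Mec}. On $\mathrm{SU}(N)^n$ and $\mathrm U(N)^n$, every real function $F$ that is $1$-Lipschitz for the Riemannian metric induced by $\|\cdot\|_2$ satisfies
\begin{equation}\label{eq-conc}
\mathrm{Haar}(|F-\E F|\geq t)\leq2\re^{-\kappa Nt^2},
\end{equation}
with a universal $\kappa>0$. If $Y$ is Haar on $\mathrm{SU}(N)$ and $\omega$ is independent and uniform on $[0,2\pi/N]$, then $\re^{\mathrm i\omega}Y$ is Haar on $\mathrm U(N)$. On both groups, $\E|\Tr Y^m|^2=\min\{m,N\}$ for $m\geq1$.

\medskip
\underline{Traces.} Work first on $\mathrm U(N)^n$. Let $e_m$ be the largest $L^2$ norm of $\tr u(X)$ over nontrivial words of length at most $m$, with $e_0=0$. Up to conjugation and inversion, we may assume that $u$ is cyclically reduced and begins with some $x_i$. Integrate by parts in $X_i$. The resulting Schwinger--Dyson equation expresses $\E\tr u$ as a signed sum of fewer than $m$ terms $\E[\tr u'\tr u'']$. Here $u=u'u''$ is cut just before a later $x_i$ or just after an $x_i^{-1}$, so both factors are nontrivial and shorter. Together with~\eqref{eq-conc}, this gives
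\[
e_m\leq me_{m-1}^2+\cO(m/N).
\]
By induction, $e_m=\cO(m/N)$ for $m\leq\ln^2N$. Passing to $\mathrm{SU}(N)$ changes $\Tr u$ by $\cO(m)$. Since $\Tr u$ is $m\sqrt N$-Lipschitz, \eqref{eq-conc} and a union bound over $\re^{\cO(\ln^2N)}$ words show that the trace condition in $\Omega_\delta$ fails only on a negligible event.

\medskip
\underline{Gap.} We use the argument behind the quantum Cheeger inequality~\cite{Has}. Suppose that $\gap(X)<\delta$, as witnessed by a traceless Hermitian matrix $H$ with $\|H\|_2=1$. Subtract a median eigenvalue from $H$. Let $Y\geq0$ be the positive or the negative part of the result, whichever is larger in $\|\cdot\|_2$. Then $\mathrm{rank}\,Y\leq N/2$, $\|Y\|_2^2\geq1/2$ and $\|[X_i,Y]\|_2\leq\|[X_i,H]\|_2$. For the spectral projections $P_t=1_{Y^2>t}$, the Cauchy--Schwarz inequality in an eigenbasis gives
\[
\int_0^\infty\sum_{i=1}^2\|[X_i,P_t]\|_2^2\,\dx t\leq2\|Y\|_2\sum_{i=1}^2\|[X_i,Y]\|_2\leq4\sqrt\delta\int_0^\infty\Tr P_t\,\dx t.
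\]
So, with $\eps=2\delta^{1/4}$, some projection $P$ of rank $1\leq r\leq N/2$ satisfies $\|X_iPX_i^*-P\|_2\leq\eps\sqrt r$ for $i=1,2$.

The Grassmannian of rank-$r$ projections has real dimension $m=2r(N-r)\geq N$. By Szarek's estimates~\cite{Sza}, its covering number at Hilbert--Schmidt radius $\eps\sqrt r$ lies between $(\kappa_1/\eps)^m$ and $(\kappa_2/\eps)^m$, with universal constants. By homogeneity, a ball of radius $3\eps\sqrt r$ then has measure at most $(\kappa_3\eps)^m$. We take a union bound over a net and over $r$, and use the independence of $X_1$ and $X_2$. For small $\eps$, this gives
\[
\P_\Lambda(\gap(X)<\delta)\leq N(\kappa_2\kappa_3^2\,\eps)^N,
\]
which proves (i).

\medskip
\underline{Eigenvalues.} Extend the angles by $\alpha_{j+N}=\alpha_j+2\pi$, and put $n_C(t)=\max\{j:\alpha_j(C)\leq t\}$. The function $n_C-n_{C'}$ is $2\pi$-periodic and has mean zero. Its $L^1$ norm over a period is $d(C,C')$. By Parseval's identity,
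\[
d(C,C_*)^2=\cO(1)\sum_{m\geq1}m^{-2}\,|\Tr C^m-\Tr C_*^m|^2,
\]
and the sum has Haar expectation $\cO(\ln N)$. The map $C\mapsto(\alpha_j(C))_j$ is $1$-Lipschitz into Euclidean space, since it is the metric quotient of $G$ by conjugation onto the Weyl alcove. So $d(\cdot,C_*)$ is $\sqrt N$-Lipschitz, and~\eqref{eq-conc} completes (ii).

For (iii), the $N$-periodic sequence $y_j=\alpha_j(C)-\alpha_j(C_*)$ satisfies $y_{j+1}\geq y_j-2\pi/N$ and $|y_j|\leq3\pi$. If $|y_j|=\eta$, then at least $\eta N/4\pi$ terms in a period have modulus at least $\eta/2$. This gives the first inequality.

The number of eigenvalues of $C$ in an open arc is the number of eigenvalues of $\mathrm{Re}(\re^{\mathrm i\omega}C)$ above a threshold, for a suitable $\omega$. By interlacing, $n_C-n_{C'}$ oscillates by at most $2\,\mathrm{rank}(C-C')$. Since it has mean zero, the second inequality follows.

Finally, cut $[-2\pi,2\pi]$ into $N$ equal intervals, and record how many of $\alpha_1,\dots,\alpha_N$ fall in each. There are at most $4^N$ outcomes, and each determines every angle up to $4\pi/N$.\qed

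\begin{thebibliography}{99}\small
\bibitem{AB} M.~Atiyah and R.~Bott. The Yang--Mills equations over Riemann surfaces. \emph{Philos. Trans. Roy. Soc. London A} 308, 1983.
\bibitem{Aus} T.~Austin. Annealed almost periodic entropy. arXiv:2507.08909.
\bibitem{BBGSS} J.~Banks, J.~Breuer, J.~Garza-Vargas, E.~Seelig and B.~Simon. A useful formula for periodic Jacobi matrices on trees. \emph{Proc. Natl. Acad. Sci. USA} 121, 2024.
\bibitem{BDG} G.~Ben Arous, A.~Dembo and A.~Guionnet. Aging of spherical spin glasses. \emph{Probab. Theory Related Fields} 120, 2001.
\bibitem{Bow} L.~Bowen. The ergodic theory of free group actions: entropy and the $f$-invariant. \emph{Groups Geom. Dyn.} 4, 2010.
\bibitem{CM} B.~Collins and C.~Male. The strong asymptotic freeness of Haar and deterministic matrices. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47, 2014.
\bibitem{Dah} A.~Dahlqvist. Large $N$ limit of Wilson loops on orientable closed surfaces in the light of Koike--Schur--Weyl duality and spin networks. arXiv:2603.11374.
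\bibitem{DZ} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. Second edition, Springer, 1998.
\bibitem{DGH} R.~Ducatez, A.~Guionnet and J.~Husson. Large deviation principle for the largest eigenvalue of random matrices with a variance profile. Preprint, 2024.
\bibitem{Gol} W.~Goldman. The symplectic nature of fundamental groups of surfaces. \emph{Adv. Math.} 54, 1984.
\bibitem{GH} A.~Guionnet and J.~Husson. Large deviations for the largest eigenvalue of Rademacher matrices. \emph{Ann. Probab.} 48, 2020.
\bibitem{GHR1} A.~Guionnet, J.~Husson and J.~Reker. LDP for the largest eigenvalue of Kronecker random matrices. arXiv:2512.15953.
\bibitem{GHR2} A.~Guionnet, J.~Husson and J.~Reker. Large deviations for the largest eigenvalue of a polynomial in Gaussian matrices. arXiv:2610.25353.
\bibitem{GLM} R.~Guralnick, M.~Larsen and C.~Manack. Low degree representations of simple Lie groups. \emph{Proc. Amer. Math. Soc.} 140, 2012.
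\bibitem{Has} M.~Hastings. Random unitaries give quantum expanders. \emph{Phys. Rev. A} 76, 2007.
\bibitem{HL} H.~Helson and D.~Lowdenslager. Prediction theory and Fourier series in several variables. \emph{Acta Math.} 99, 1958.
\bibitem{Hide} W.~Hide. Effective lower bounds for spectra of random covers and random unitary bundles. arXiv:2305.04584.
\bibitem{Mag1} M.~Magee. Random unitary representations of surface groups I: asymptotic expansions. \emph{Comm. Math. Phys.} 391, 2022.
\bibitem{Mag2} M.~Magee. Random unitary representations of surface groups II: the large $n$ limit. \emph{Geom. Topol.} 29, 2025.
\bibitem{MPvH} M.~Magee, D.~Puder and R.~van Handel. Strong convergence of uniformly random permutation representations of surface groups. arXiv:2504.08988.
\bibitem{Mec} E.~Meckes. \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press, 2019.
\bibitem{Pis} G.~Pisier. A simple proof of a theorem of Kirchberg and related results on $C^*$-norms. \emph{J. Operator Theory} 35, 1996.
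\bibitem{Sen} A.~Sengupta. The volume measure for flat connections as limit of the Yang--Mills measure. \emph{J. Geom. Phys.} 47, 2003.
\bibitem{Sza} S.~Szarek. Nets of Grassmann manifold and orthogonal group. \emph{Proceedings of Research Workshop on Banach Space Theory} (Iowa City, 1981), 1982; and Metric entropy of homogeneous spaces. \emph{Banach Center Publ.} 43, 1998.
\bibitem{Voi} D.~Voiculescu. The coalgebra of the free difference quotient and free probability. \emph{Int. Math. Res. Not.}, 2000.
\bibitem{VDN} D.~Voiculescu, K.~Dykema and A.~Nica. \emph{Free Random Variables}. American Mathematical Society, 1992.
\bibitem{Zar} M.~Zargar. Random flat bundles and equidistribution. arXiv:2210.09547.
\end{thebibliography}
\end{document}
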